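\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\bE{{\mathbb E}}
\def\cC{{\mathscr C}}
\def\cE{{\mathscr E}}
\def\cO{{\mathscr O}}
\def\cW{{\mathscr W}}
\def\cX{{\mathscr X}}
\def\cZ{{\mathscr Z}}
\def\fT{{\mathfrak T}}
\def\Alb{{\mathrm{Alb}}}
\def\alb{{\mathrm{alb}}}
\def\CH{{\mathrm{CH}}}
\def\Fil{{\mathrm{Fil}}}
\def\Hom{{\mathrm{Hom}}}
\def\Ker{{\mathrm{Ker}}}
\def\Pic{{\mathrm{Pic}}}
\def\cris{{\mathrm{cris}}}
\def\dR{{\mathrm{dR}}}
\def\st{{\mathrm{st}}}
\def\reg{{\mathrm{reg}}}
\def\ur{{\mathrm{ur}}}
\def\lra{\longrightarrow}
\def\ot{\otimes}
\def\ol#1{\overline{#1}}
\def\wh#1{\widehat{#1}}

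\begin{document}
\title{Unramified Cohomology and the $p$-adic Cycle Map of Surfaces over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In \cite{SS1}, \cite{SS2} and \cite{SS3}, Saito and Sato studied algebraic cycles
on regular projective schemes over the integer ring $\cO_K$ of a $p$-adic field $K$.
Let $\cX$ be smooth and projective over $\cO_K$ of relative dimension $2$,
with function field $F$. For $n$ prime to $p$, they proved that the cycle map
$\CH^2(\cX)/n\to H^4(\cX,\mu_n^{\ot2})$ is bijective and that the unramified
part of $H^3(F,\mu_n^{\ot2})$ vanishes \cite{SS1}.
For powers of $p$, the cycle map takes the form
\[
\varrho_r:\CH^2(\cX)/p^r\lra H^4(\cX,\fT_r(2)),
\]
where $\fT_r(2)$ is the {\it $p$-adic \'etale Tate twist} \cite{Sato}.
They proved that $\varrho_r$ is surjective and left its injectivity open \cite{SS3}.
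They also asked whether the {\it unramified cohomology group}
$H^3_\ur(F,\Q_p/\Z_p(2))$ is finite (\cite{SS2} \S1;
see \S\ref{twist-sect} for the definition).
Their approach to that question assumes that the $p$-adic regulator on $K_1$
is onto the Bloch--Kato group $H^1_g$, which is false for some surfaces \cite{AS}.

In this paper we answer both questions for surfaces with good reduction.
We prove the following, with no condition on $p$, on the ramification of $K$,
or on the geometric genus.
\begin{itemize}
\item $H^3_\ur(F,\Q_p/\Z_p(2))=0$.
\item $\varrho_r$ is bijective for all $r\geq1$.
\item $H^3(F,\mu_{p^r}^{\ot2})$ satisfies the Hasse principle with respect to
the prime divisors of $\cX$.
\end{itemize}
These are Theorems \ref{main1}, \ref{main2} and Corollary \ref{hasse}
in \S\ref{main-sect}.
Saito and Sato's questions also concern semistable schemes and higher dimensions,
and we do not settle those cases.

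The key is Theorem \ref{exp-thm} in \S\ref{exp-sect2}, which holds for surfaces
with arbitrary reduction. It says that the Bloch--Kato exponential map of
$H^2(\ol U,\Q_p(2))$ is {\it zero} when $U$ is the complement of a suitable
union of hyperplane sections. To prove it we move the hyperplanes.
The Frobenius invariant classes are horizontal for the Gauss--Manin connection,
and a monodromy computation (\S\ref{conf-sect}) puts them in general position
with respect to the Hodge filtration.
In \S\ref{reg-sect} we apply the results to express the corank of the
$p$-primary torsion in the Chow group of $0$-cycles by the rank of the $p$-adic regulator.

We close with the related works. Asakura \cite{A} used classes supported on a curve
to find a quintic surface with infinite $p$-primary torsion.
Proposition \ref{coniveau} shows that on any surface with good reduction
all of $H^1_f$ is supported on curves.
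The $p$-adic completion of the Albanese kernel, which is the subject of
Proposition \ref{cycles}, was studied for products of curves by Raskind and Spiess \cite{RS};
see \cite{GR} for recent progress. For the relation of $\varrho_r$ to
infinitesimal deformations of cycles, see \cite{KEW} and \cite{Lu}.
We borrow two ideas. Controlling a $p$-adic period map by complex monodromy
is due to Lawrence and Venkatesh \cite{LV}, and we use it through the work of
Shimizu \cite{Sh} and Betts--Stix \cite{BS}.
Passing from rational to integral statements by the torsion-freeness of the cohomology
of a function field is an argument familiar from \cite{CTV}.

\section{Configurations of Hyperplane Sections}\label{conf-sect}
In this section the base field is $\C$ and homology has $\Q$-coefficients.

\subsection{Definition}\label{conf-defn}
Let $X$ be a connected smooth projective surface and $L$ a very ample line bundle.
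Put $P=|L|$ and $d=(L\cdot L)$. Let $q$ be the irregularity of $X$ and $g$ the genus of a smooth
member of $P$. We assume
\begin{equation}\label{assume}
d\geq4,\qquad g>q.
\end{equation}
For $m\geq3$, let $S\subset P^m$ be the dense open set of tuples $s=(C_1,\ldots,C_m)$
of distinct smooth curves whose union is a normal crossing divisor.
We call $s$ a {\it configuration}.

For a nonempty subset $I\subset\{1,\ldots,m\}$, let $C_I=\bigcup_{i\in I}C_i$,
let $\Gamma_I$ be its dual graph, and put
\[
E_I:=H_2(X,C_I)\cong H^2(X\setminus C_I,\Q(2)).
\]
These form local systems on $S$. All the $C_i$ have the same class, and
$H_1(C_i)\to H_1(X)$ is surjective. Hence there are exact sequences
\begin{gather}
0\lra H_2(X)/\Q[C_1]\lra E_I\lra H_1(C_I)\lra H_1(X)\lra0,\label{seq1}\\
0\lra\bigoplus_{i\in I}H_1(C_i)\lra H_1(C_I)\lra H_1(\Gamma_I)\lra0.\label{seq2}
\end{gather}
The map $E_I\to H_1(\Gamma_I)$ is surjective, and we denote its kernel by $E'_I$.
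We write $E$, $E'$ when $I=\{1,\ldots,m\}$, and $E_i$, $E_{ij}$, $E'_{ij}$ when
$I=\{i\}$, $\{i,j\}$.
By \eqref{seq1} and \eqref{seq2}, each $E_I$ is a subspace of $E$, and
\begin{equation}\label{alb-part}
E'_I\Big/\sum_{i\in I}E_i\cong
\Ker\Big[\bigoplus_{i\in I}H_1(X)e_i\overset{\mathrm{sum}}{\lra}H_1(X)\Big].
\end{equation}
In particular
\begin{equation}\label{triangle}
E'_{ij}\subset E'_{ik}+E'_{jk}\qquad\text{for distinct }i,j,k.
\end{equation}
The quotient $R_{ij}:=E_{ij}/E'_{ij}=H_1(\Gamma_{ij})$ is the space of divisors of degree $0$
supported on the $d$ points $C_i\cap C_j$. Put
\[
E^\flat:=\sum_{i<j}E_{ij},\qquad\text{so that}\quad
E'\subset E^\flat,\quad E^\flat/E'=\bigoplus_{i<j}R_{ij}.
\]

\subsection{Monodromy}
Fix $s\in S$ and put $\pi=\pi_1(S,s)$.
Let $\pi^{(i)}\subset\pi$ be the subgroup of loops along which only $C_i$ moves.
Here $C_i$ runs over a dense Zariski open set of $P$.
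We repeatedly use the fact that a dense open immersion of smooth connected varieties
is surjective on fundamental groups.

\begin{lem}\label{mono-lem1}
The space $E_i$ has no nonzero quotient on which $\pi^{(i)}$ acts trivially.
\end{lem}
\begin{proof}
We use the theory of Lefschetz pencils \cite{La}.
The space $H_2(X,C_i)$ is spanned by the thimbles $\Delta$ of a pencil through $C_i$.
The vanishing cycles $\delta=\partial\Delta$ are conjugate up to sign, and they span
$V=\Ker[H_1(C_i)\to H_1(X)]$. Since $g>q$, they are all nonzero.
Let $T$ be the local monodromy attached to $\Delta$.
It is the identity outside a small ball $B\subset X$ around the node,
and $H_2(B,B\cap C_i)=\Q\Delta$. So $Ta-a\in\Q\Delta$ for $a\in E_i$.
Applying $\partial$ and the Picard--Lefschetz formula, we get
\[
Ta-a=\pm\langle\partial a,\delta\rangle\Delta.
\]
We have $\partial E_i=V$, and the intersection form on $V$ is nondegenerate.
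Hence $\Delta\in(T-1)E_i$.
\end{proof}

\begin{lem}\label{mono-lem2}
Let $Q$ be a simple $\Q[\pi]$-module. Then every $\pi$-linear map
$\phi:E_{ij}\to Q$ vanishes on $E'_{ij}$.
\end{lem}
\begin{proof}
If $\phi(E_i)\neq0$, then $\phi(E_i)=Q$. So $\pi^{(j)}$ acts trivially on $Q$,
and $\phi(E_j)=0$ by Lemma \ref{mono-lem1}.
By symmetry we may therefore assume $\phi(E_j)=0$.
The exact sequence of the triple $(X,C_i\cup C_j,C_j)$ gives
\[
E_{ij}/E_j=H_1(C_i,C_i\cap C_j),\qquad E'_{ij}/E_j=H_1(C_i).
\]
Suppose $\phi(H_1(C_i))\ne0$. Then $\pi^{(j)}$ acts trivially on $Q$.
Take distinct points $x,y\in C_i\cap C_j$ and a path $c$ on $C_i$ from $y$ to $x$.
As $C_j$ varies, the triples $(C_j,x,y)$ form a dense open subset of a projective bundle over
the complement of the diagonal in $C_i\times C_i$.
So for each loop $\gamma$ on $C_i$ based at $x$, there is an element of $\pi^{(j)}$ along which,
up to homotopy, $x$ traces $\gamma$ and $y$ stays fixed.
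It sends $c$ to $c+\gamma$. Hence $\phi(\gamma)=0$ for all $\gamma$, a contradiction.
\end{proof}

\begin{prop}\label{mono-prop}
Let $G$ be the Zariski closure of the image of $\pi$ in $\mathrm{GL}(E^\flat)$.
Then $G$ contains all the automorphisms
\[
1+\sum_{i<j}u_{ij},\qquad u_{ij}\in\Hom(R_{ij},E'_{ij}).
\]
\end{prop}
\begin{proof}
Let $G^{(i)}\subset G$ be the normal subgroup which acts trivially on $E_{kl}$
whenever $i\notin\{k,l\}$. It contains the image of $\pi^{(i)}$.
Fix $i<j$ and put $N=G^{(i)}\cap G^{(j)}$.
Then $N$ acts trivially on $E_{kl}$ for $\{k,l\}\ne\{i,j\}$, and hence on $E'$ by \eqref{triangle}.

By the uniform position theorem (\cite{ACGH} III \S1), both $\pi^{(i)}$ and $\pi^{(j)}$
act on $C_i\cap C_j$ through the full symmetric group.
The group $N$ contains $[G^{(i)},G^{(j)}]$. So it acts on $R_{ij}$ through a finite group containing
the alternating group, and this action is absolutely irreducible because $d\geq4$.
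Let $N_0\subset N$ be its kernel. It is a linear subspace of $\Hom(R_{ij},E'_{ij})$
stable under conjugation by $N$. Therefore
\[
N_0=\Hom(R_{ij},E'')
\]
for a subspace $E''\subset E'_{ij}$, which is $G$-stable since $N_0$ is normal in $G$.

The finite group $N/N_0$ acts on $E_{ij}/E''$, and the invariant part is $E'_{ij}/E''$.
Averaging gives a projection $E_{ij}/E''\to E'_{ij}/E''$, which is $G$-linear
since $N$ is normal. By Lemma \ref{mono-lem2}, $E'_{ij}/E''$ has no simple quotient.
Thus $E''=E'_{ij}$.
\end{proof}

\section{Exponential Map of $H^2$ of the Complement}\label{exp-sect}
In this section the base field $K$ is an extension of $\Q_p$ of degree $n$.
A bar denotes the base change to $\ol K$.

\subsection{}\label{exp-sect1}
For a de Rham representation $V$ of the absolute Galois group $G_K$,
there is an exact sequence (\cite{BK} Corollary 3.8.4)
\begin{equation}\label{exp}
D_\cris(V)^{\varphi=1}\lra D_\dR(V)/\Fil^0\overset{\exp}{\lra}H^1_e(K,V)\lra0,
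\end{equation}
and $H^1_f(K,V)/H^1_e(K,V)\cong D_\cris(V)/(1-\varphi)$.
For an abelian group $M$ we write
\[
M^\wedge:=\big(\varprojlim_rM/p^r\big)\ot_\Z\Q.
\]
If $B$ is an abelian variety over $K$, then the logarithm and the Kummer map give
\begin{equation}\label{kummer}
\mathrm{Lie}(B)\cong B(K)^\wedge\cong H^1_e(K,V_pB)=H^1_f(K,V_pB)
\end{equation}
(\cite{BK} Examples 3.10.1 and 3.11). In particular $D_\cris(V_pB)^{\varphi=1}=0$.

Let $X$ be a geometrically connected smooth projective surface over $K$, with second Betti number $b_2$.
The definitions of \S\ref{conf-defn} make sense over $K$.
They give $\Q_p$-local systems $\bE_I\supset\bE'_I$ on $S$,
and algebraic vector bundles $\cE_I\supset\cE'_I$ with the Gauss--Manin connection
and the Hodge filtration. The stalk of $\bE$ at $s=(C_1,\ldots,C_m)\in S(K)$ is
\[
\bE_s=H^2(\ol U_s,\Q_p(2)),\qquad U_s:=X\setminus(C_1\cup\cdots\cup C_m).
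\]
We say that $s$ is {\it split} if all the nodes of $C_1\cup\cdots\cup C_m$ are $K$-rational.
This is an open condition on $S(K)$.

\begin{prop}\label{flat}
For $s\in S(K)$ there are filtered isomorphisms $D_\dR(\bE_{I,s})\cong\cE_{I,s}$,
compatible with the inclusions and with the subobjects $\bE'_I$, $\cE'_I$.
Every $s_0\in S(K)$ has a neighborhood on which the parallel transport
$\cE_{s_0}\to\cE_s$ converges and carries $D_\cris(\bE_{s_0})^{\varphi=1}$ onto
$D_\cris(\bE_s)^{\varphi=1}$.
\end{prop}
\begin{proof}
Let $\cC_i\subset X\times S$ be the $i$-th universal curve.
The duals of $\bE_I$ and $\cE_I$ are the second cohomology of the total complex of
direct images of the diagram
\[
X\times S\longleftarrow\coprod_{i\in I}\cC_i\leftleftarrows\coprod_{i<j\in I}\cC_i\cap\cC_j
\]
of smooth proper $S$-schemes. For a smooth proper $f:T\to S$,
the relative comparison theorem (\cite{Sch} Theorem 8.8) is given by the natural
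horizontal filtered quasi-isomorphisms
\[
Rf_*\wh\Z_p\ot\cO\mathbb B_{\dR,S}\lra
Rf_*(\cO\mathbb B_{\dR,T}\ot\Omega^\bullet_{T/S})\longleftarrow
Rf_*\Omega^\bullet_{T/S}\ot\cO\mathbb B_{\dR,S}.
\]
They are functorial in $T$, so they pass to the total complex and respect its filtration by
the columns of the diagram, which defines $\bE'_I$ and $\cE'_I$.
The Hodge spectral sequence of the total complex degenerates \cite{D}.
Hence $\bE_I$ is a de Rham local system with associated filtered connection $\cE_I$.
Taking stalks (\cite{LZ} Theorem 3.9) gives the first assertion.

The second follows from a theorem of Shimizu \cite{Sh}, in the form given in
\cite{BS} \S3 (see also \cite{Be}). It states that if the connection of a de Rham
$\Z_p$-local system on a closed polydisc has a basis of horizontal sections,
then the parallel transport between two $K$-points is induced by an isomorphism of the
$(\varphi,N,G_K)$-modules $D_{\mathrm{pst}}$ of the stalks.
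The hypothesis holds on a small polydisc around $s_0$.
\end{proof}

\begin{lem}\label{lambda}
Suppose that $d\geq2b_2+2$ and that $s$ is split. Then for each $i<j$ there is an element of
$D_\cris(\bE_{ij,s})^{\varphi=1}$ which does not belong to $\cE'_{ij,s}$.
\end{lem}
\begin{proof}
De Rham representations are potentially semistable, so $D_\st$ is exact on them.
Let $h^a(V)$ be the $\Q_p$-dimension of the $a$-th cohomology of the complex
\[
D_\st(V)\xrightarrow{(1-\varphi,\,N)}D_\st(V)^{\oplus2}
\xrightarrow{(N,\,p\varphi-1)}D_\st(V)
\]
(cf.\ \cite{FP} I.3). Its $H^0$ is $D_\cris(V)^{\varphi=1}$,
its $H^2$ is dual to $D_\cris(V^*(1))^{\varphi=1}$,
and its Euler characteristic is $0$.
Thus $h^1(V)\leq2\dim V$, and $h^1(V_pB)=0$ for an abelian variety $B$.

By \eqref{seq1} and \eqref{seq2}, $\bE'_{ij,s}$ is an extension of some $V_pB$ by a
representation of dimension $b_2-1$. Hence $h^1(\bE'_{ij,s})\leq2b_2$.
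The quotient $\bE_{ij,s}/\bE'_{ij,s}$ is the trivial representation, of dimension $d-1>2b_2$.
The assertion follows from the long exact sequence.
\end{proof}

\subsection{Main Theorem}\label{exp-sect2}
\begin{thm}\label{exp-thm}
Assume \eqref{assume} and $d\geq2b_2+2$.
Let $C,D\in P(K)$ be smooth curves which meet transversally in $d$ rational points,
and let $\Omega$ be a neighborhood of $C$ in $P(K)$.
Then there are an integer $m\geq3$ and a nonempty open set
$\Sigma\subset S(K)\cap\Omega^m$ of split configurations such that
\[
H^1_e\big(K,H^2(\ol U_s,\Q_p(2))\big)=0\qquad\text{for all }s\in\Sigma.
\]
\end{thm}
The numerical conditions hold for all high powers of an ample line bundle,
and $C$, $D$ exist after a finite extension of $K$.

\begin{proof}
Put $a_1=n\dim E_1$ and $a_2=2nq$. These numbers do not depend on $m$.
Let $m$ be a prime number with $m>2(a_1+a_2)$.
Take $m$ distinct members of the pencil spanned by $C$ and $D$, all close to $C$.
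Any two of them meet transversally in $C\cap D$.
A small general perturbation of them is a split configuration $s_0$
in the interior of $\Omega^m$.

Let $t=(t_1,t_2,\ldots)$ be affine coordinates centered at $s_0$.
Choose $\lambda_{ij}\in D_\cris(\bE_{ij,s_0})^{\varphi=1}$ as in Lemma \ref{lambda},
and extend it to a horizontal section $\lambda_{ij}(t)$ of $\cE$ near $s_0$.
By Proposition \ref{flat} and \eqref{exp}, it suffices to find arbitrarily small $t$ for which
\begin{equation}\label{span}
\text{the elements $\lambda_{ij}(t)$ span $\cE_t/\Fil^0$ over $\Q_p$,}
\end{equation}
since this is an open condition.

Trivialize $\cE/\Fil^0$ algebraically near $s_0$. The image of $\lambda_{ij}(t)$ becomes a vector of
convergent power series over $K$. Let $\sigma$ run over the $n$ embeddings $K\to\ol\Q_p$,
and introduce an independent set of variables $t_\sigma$ for each $\sigma$.
Let $M((t_\sigma)_\sigma)$ be the matrix whose columns are the vectors
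\[
\big(\lambda^\sigma_{ij}(t_\sigma)\big)_\sigma\in\bigoplus_\sigma\cE^\sigma_{t_\sigma}/\Fil^0,
\qquad i<j.
\]
Condition \eqref{span} says that $M$ is surjective at $t_\sigma=\sigma(t)$.
The $\sigma(t)$ are obtained from the $\Q_p$-coordinates of $t$ by an invertible linear substitution.
A nonzero convergent power series does not vanish on a neighborhood of $0$ in a
$\Q_p$-vector space. So it is enough to show that the rows of $M$ are linearly independent
over the ring of formal power series in the $t_\sigma$.

Suppose that they are not. Fix an isomorphism $\ol\Q_p\cong\C$.
The $\lambda^\sigma_{ij}$ are formal horizontal sections of algebraic connections at a regular point,
so they also converge in the complex topology. They extend to the universal covering of $S^\sigma(\C)$.
By analytic continuation, the above vectors fail to span at every point of the universal
covering of $\prod_\sigma S^\sigma(\C)$. In particular the vectors
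\begin{equation}\label{translate}
(g_\sigma\lambda^\sigma_{ij})_\sigma,\qquad i<j,
\end{equation}
do not span $\bigoplus_\sigma\cE^\sigma_{s_0}/\Fil^0$, for any elements $g_\sigma$ of the
monodromy groups. This is a Zariski closed condition on $(g_\sigma)_\sigma$.
So it holds for all $g_\sigma\in G^\sigma(\C)$, where $G^\sigma$ is the group of
Proposition \ref{mono-prop} for the complex surface $X^\sigma$.

Let $A_i\subset A'_{ij}\subset A'$ be the direct sums over $\sigma$ of the fibers of
$\cE_i^\sigma\subset\cE'^\sigma_{ij}\subset\cE'^\sigma$ at $s_0$.
Each $\lambda_{ij}^\sigma$ has a nonzero image in $R^\sigma_{ij}\ot\C$.
By Proposition \ref{mono-prop}, we can therefore add to the vectors
$(\lambda^\sigma_{ij})_\sigma$ arbitrary elements of $A'_{ij}$, independently for all $i<j$.
Moreover $\cE_I=\cE'_I+\Fil^0\cE_I$, because $H_1(\Gamma_I)$ has type $(0,0)$.
Hence, modulo $\Fil^0$, the vectors \eqref{translate} can be made equal to any given
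$v_{ij}\in A'_{ij}$. We get a contradiction once we find $v_{ij}$ which span $A'$.

Regard the indices as elements of $\Z/m$. The unordered pairs $\{i,i+a\}$ with $i\in\Z/m$ and
$1\leq a\leq a_1+a_2$ are all distinct. For $1\leq a\leq a_1$, let the $v_{i,i+a}$ be
a basis of $A_i$. Let $h_a$ ($a_1<a\leq a_1+a_2$) be a basis of
$\bigoplus_\sigma H_1(X^\sigma,\C)$, and for these $a$ let $v_{i,i+a}$ be a lifting of
$h_a(e_i-e_{i+a})$ in \eqref{alb-part}.
Since $m$ is prime, for each $a$ the vectors $e_i-e_{i+a}$ span the space of vectors with sum $0$.
By \eqref{alb-part} the $v_{i,i+a}$ span $A'$. This completes the proof.
\end{proof}

\begin{cor}\label{loops}
Let $s=(C_1,\ldots,C_m)\in\Sigma$, and let $J_i$ be the Jacobian of $C_i$. Then
\[
\Ker\Big[\bigoplus_iJ_i(K)^\wedge\lra\Alb_X(K)^\wedge\Big]
\]
is spanned over $\Q_p$ by tuples $(D_i)_i$, where $D_i$ is a divisor of degree $0$ on $C_i$ and
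$\sum_iD_i=0$ as a cycle on $X$.
\end{cor}
\begin{proof}
Let $B$ be the identity component of $\Ker[\prod J_i\to\Alb_X]$.
By \eqref{kummer} the kernel in question is $H^1_e(K,V_pB)$.
Let $\Gamma$ be the dual graph of $s$. By \eqref{seq1} and \eqref{seq2},
$\bE_s$ has a quotient $V$ which is an extension of $H_1(\Gamma,\Q_p)$ by $V_pB$.
Theorem \ref{exp-thm} and \eqref{exp} give $H^1_e(K,V)=0$.
Hence $H^1_e(K,V_pB)$ lies in the image of the connecting map
$H_1(\Gamma,\Q_p)\to H^1(K,V_pB)$.

A cycle on $\Gamma$ defines a tuple $(D_i)_i$ as in the statement:
an edge $x$ oriented from $C_i$ to $C_j$ contributes $x$ to $D_i$ and $-x$ to $D_j$.
The $p$-adic $H_1$ of the nodal curve $\bigcup\ol C_i$ is the Tate module of the resulting
$1$-motive $[H_1(\Gamma,\Z)\to\prod J_i]$ (\cite{D} 10.3).
So the connecting map sends the cycle to the Kummer class of $(D_i)_i$, up to sign.
\end{proof}

\section{Unramified Cohomology of Surfaces with Good Reduction}\label{ur-sect}
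In this section $\cX$ is a smooth projective scheme over $\cO_K$ of relative dimension $2$
with geometrically connected fibers. We denote the generic fiber by $X$,
the special fiber by $Y$ and the function field by $F$.

\subsection{$p$-adic \'etale Tate twists}\label{twist-sect}
The $p$-adic \'etale Tate twist $\fT_r=\fT_r(2)$ is a complex of \'etale sheaves on $\cX$
which restricts to $\mu_{p^r}^{\ot2}$ on $X$. Following \cite{SS2}, put
\[
H^3_\ur(F,\Z/p^r(2)):=\Ker\Big[H^3(F,\mu_{p^r}^{\ot2})\lra
\bigoplus_{x\in\cX^1}H^4_x(\cX,\fT_r)\Big],
\]
where $\cX^1$ is the set of points of codimension $1$.
The direct limit over $r$ is $H^3_\ur(F,\Q_p/\Z_p(2))$.
We write $\wh H^i(-):=\varprojlim_rH^i(-,\fT_r)$.

By the weights of crystalline cohomology we have
\begin{equation}\label{weights}
H^0(K,H^3(\ol X,\Q_p(2)))=H^2(K,H^1(\ol X,\Q_p(2)))=0,
\end{equation}
so that $H^3(X,\Q_p(2))=H^1(K,V)$ with $V:=H^2(\ol X,\Q_p(2))$.
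For the same reason $H^1_f(K,V)=H^1_e(K,V)\cong H^2_\dR(X/K)/\Fil^2$.
We use the following known results.
\begin{enumerate}
\item[(T1)] There are distinguished triangles $\fT_1\to\fT_{r+1}\to\fT_r\to\fT_1[1]$,
and the groups $H^i(\cX,\fT_r)$ are finite (\cite{Sato} \S4.3, \S10).
\item[(T2)] For a closed subset $\cZ\subset\cX$ of codimension $\geq2$, the group
$H^4_\cZ(\cX,\fT_r)$ is the group of cycles of codimension $2$ supported on $\cZ$, modulo $p^r$.
This is compatible with $r$ and defines $\varrho_r$. There is an exact sequence
\begin{equation}\label{BO}
H^3(\cX,\fT_r)\lra H^3_\ur(F,\Z/p^r(2))\lra\CH^2(\cX)/p^r
\overset{\varrho_r}{\lra}H^4(\cX,\fT_r).
\end{equation}
The middle map extends a class to some $\cX\setminus\cZ$ and takes
its boundary in $H^4_\cZ(\cX,\fT_r)$ (\cite{Sato}, \cite{SS2} \S4).
\item[(T3)] $\varrho_r$ is surjective (\cite{SS3} Theorem 1.3.1).
\item[(T4)] The image of $\wh H^3(\cX)\ot\Q$ in $H^1(K,V)$ is $H^1_f(K,V)$.
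This is Schneider's conjecture on $p$-adic points, proved by Langer--Saito \cite{LS} and
Nekov\'a\v r \cite{Ne} by means of syntomic cohomology (see also \cite{Ni}).
For $p\leq3$ the comparison of $\fT_r$ with the syntomic complex holds up to a power of $p$
independent of $r$ \cite{EN}, which is enough.
\item[(T5)] By the Merkurjev--Suslin theorem \cite{MS}, $H^3(F,\mu_{p^r}^{\ot2})$ is the
$p^r$-torsion subgroup of $H^3(F,\Q_p/\Z_p(2))$. Hence $\wh H^3(F)$ is a Tate module,
and it is torsion-free.
\end{enumerate}

\subsection{Cycles and classes supported on configurations}
\begin{prop}\label{coniveau}
The map $\wh H^3(\cX)\to\wh H^3(F)$ is zero.
\end{prop}
\begin{proof}
By (T5) it suffices to show that the image is torsion.
By (T4) and the corestriction, it suffices to show that after a finite extension of $K$
every $\xi\in H^1_e(K,V)\subset H^3(X,\Q_p(2))$ vanishes on a dense open set.
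So we may assume that Theorem \ref{exp-thm} applies.
Take $s\in\Sigma$ and put $U=U_s$.

The image of $\xi$ in $H^1(K,H^2(\ol U,\Q_p(2)))$ belongs to $H^1_e$, and hence is zero.
So $\xi|_U$ comes from $H^2(K,H^1(\ol U,\Q_p(2)))$.
Let $f_i$ $(i<m)$ be a function with divisor $C_i-C_m$.
Then $H^1(\ol U,\Q_p(1))$ is the direct sum of $H^1(\ol X,\Q_p(1))$ and the lines
spanned by the Kummer classes $(f_i)$. By \eqref{weights},
\[
\xi|_U=\sum_{i<m}c_i\cup(f_i),\qquad c_i\in H^2(K,\Q_p(1)).
\]
Let $C_i^\circ$ be $C_i$ with the nodes removed.
The residue along $C_i^\circ$ of the left hand side is zero, and that of
the right hand side is $\pm c_i$. Since $C_i$ is smooth and has a rational point,
so does $C_i^\circ$. Hence $c_i=0$ and $\xi|_U=0$.
\end{proof}

\begin{prop}\label{cycles}
Let $z$ be a cycle of codimension $2$ on $\cX$ with coefficients in $\Q_p$.
If its class in $H^4(X,\Q_p(2))$ is zero, then $z=0$ in $\CH^2(\cX)^\wedge$.
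\end{prop}
\begin{proof}
We are free to replace $K$ with a finite extension.
A curve $T\subset Y$ lies on an integral divisor of $\cX$ which is flat over $\cO_K$.
On this divisor take a rational function which vanishes at the generic point of $T$ and is
a unit at the other generic points of the special fiber.
It shows that a positive multiple of $T$ is rationally equivalent to a horizontal cycle.
So we may assume that $z$ is horizontal, with reduced support $\cZ$.

We call a smooth ample curve $C\subset X$ {\it admissible} if the special fiber of its
closure $\cC$ is geometrically irreducible.
Then $\CH_1(\cC)\to\Pic(C)$ is surjective with finite kernel.
Hence taking closures defines a $\Q_p$-linear map
\[
\rho_C:\Pic^0(C)^\wedge\lra\CH^2(\cX)^\wedge.
\]

There is an admissible curve $C_0$ containing $\cZ_K$, after an extension of $K$.
Indeed, for $l\gg0$ the sections of $\cO_\cX(l)$ vanishing on $\cZ$ map onto the sections of
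$\cO_Y(l)$ vanishing on the finite scheme $\cZ\cap Y$.
By Bertini's theorem a general section of the latter kind has a geometrically irreducible zero locus.
Its liftings are Zariski dense among the sections on $X$ vanishing on $\cZ_K$,
so one of them defines a smooth curve.

By the assumption, $z_K$ has degree $0$ and trivial class in
$H^1(K,H^3(\ol X,\Q_p(2)))=H^1(K,V_p\Alb_X)$. By \eqref{kummer} we have
$z=\rho_{C_0}(\zeta)$, where $\zeta$ lies in the kernel of
\[
\alb:\Pic^0(C_0)^\wedge\lra\Alb_X(K)^\wedge.
\]
It remains to show that $\rho_{C_0}$ factors through $\alb$.

Let $L$ be a high power of $\cO_X(1)$. Choose an admissible $C\in P$ transversal to $C_0$,
and a smooth $D\in P$ transversal to $C$.
Enlarge $K$ so that the points of $C\cap C_0$ and $C\cap D$ are rational.
Let $\Omega$ be a small neighborhood of $C$ in $P(K)$.
Its members are smooth and have the same special fiber as $C$, so they are admissible.
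Following one point of $C\cap C_0$ defines a map
$\Omega\to C_0(K)$, $C'\mapsto x(C')\in C'\cap C_0$.
This is a submersion because $L$ has no base points.

Take $(C_1,\ldots,C_m)\in\Sigma$ as in Theorem \ref{exp-thm}.
The map $\sum_i\rho_{C_i}$ kills the tuples $(D_i)_i$ of Corollary \ref{loops}.
Hence there is a linear map $\theta:\Alb_X(K)^\wedge\to\CH^2(\cX)^\wedge$ such that
$\rho_{C_i}=\theta\circ\alb$ for $1\leq i\leq m$.
It is determined by $C_2$ alone, because $J_2(K)^\wedge\to\Alb_X(K)^\wedge$ is surjective.
Fix $o\in C_2(K)$, and write $[x]$ for the class of the closure of $x\in X(K)$.
Passing through a point of $C_1\cap C_2$, we get
\begin{equation}\label{theta}
[x]-[o]=\theta(\alb(x-o))
\end{equation}
for all $x\in C_1(K)$.

Now move $C_1$ in a small open set and keep $C_2,\ldots,C_m$ fixed.
The configuration stays in $\Sigma$, and $\theta$ does not change.
So \eqref{theta} holds for the points $x(C_1)$, which fill a nonempty open subset of $C_0(K)$.
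The differences of such points generate an open subgroup of $\Pic^0(C_0)$,
which has finite index. Therefore $\rho_{C_0}=\theta\circ\alb$.
\end{proof}

\subsection{Main Theorems}\label{main-sect}
\begin{thm}\label{main1}
$H^3_\ur(F,\Z/p^r(2))=0$ for all $r\geq1$. Hence $H^3_\ur(F,\Q_p/\Z_p(2))=0$.
\end{thm}
\begin{proof}
Let $\alpha\in H^3_\ur(F,\Z/p^r(2))$. Extend it to a class $\alpha_r\in H^3(\cW,\fT_r)$,
where $\cW=\cX\setminus\cZ$ and $\cZ$ has codimension $\geq2$.
By (T1) and (T3) we can enlarge $\cZ$ so that $H^4_\cZ(\cX,\fT_1)\to H^4(\cX,\fT_1)$ is
surjective. Then the boundary map
\[
\partial:H^4(\cW,\fT_1)\lra H^5_\cZ(\cX,\fT_1)
\]
is injective.

We claim that $H^3(\cW,\fT_{l+1})\to H^3(\cW,\fT_l)$ is surjective for all $l\geq1$.
Let $\beta$ be the connecting map of the triangle in (T1), and let $a\in H^3(\cW,\fT_l)$.
By (T2), $\partial a$ lifts to $H^4_\cZ(\cX,\fT_{l+1})$. Hence
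$\partial\beta(a)=\pm\beta(\partial a)=0$, so $\beta(a)=0$. This proves the claim.
Thus $\alpha_r$ is a component of an element $\wh\alpha=(\alpha_l)_l\in\wh H^3(\cW)$.

The boundary of $\wh\alpha$ is a cycle $z$ supported on $\cZ$ with coefficients in $\Z_p$,
and its class in $\wh H^4(\cX)$ is zero.
By Proposition \ref{cycles}, there is $e\geq0$ such that $p^ez=0$ in $\CH^2(\cX)/p^l$ for all $l$.
By \eqref{BO}, the sets
\[
\{\xi\in H^3(\cX,\fT_l)\mid\xi|_F=p^e\alpha_l|_F\}
\]
are nonempty. They are finite and form an inverse system,
so $p^e\wh\alpha|_F$ comes from $\wh H^3(\cX)$.
It is zero by Proposition \ref{coniveau}. Now (T5) gives $\wh\alpha|_F=0$, and in particular $\alpha=0$.
\end{proof}

\begin{thm}\label{main2}
The cycle map $\varrho_r:\CH^2(\cX)/p^r\to H^4(\cX,\fT_r(2))$ is bijective for all $r\geq1$.
\end{thm}
\begin{proof}
It is injective by \eqref{BO} and Theorem \ref{main1}, and surjective by (T3).
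\end{proof}

\begin{cor}\label{hasse}
Let $F_x$ be the completion of $F$ at $x\in\cX^1$. Then the map
\[
H^3(F,\mu_{p^r}^{\ot2})\lra\prod_{x\in\cX^1}H^3(F_x,\mu_{p^r}^{\ot2})
\]
is injective.
\end{cor}
\begin{proof}
The henselization of $F$ at $x$ has the same Galois group as $F_x$.
By excision, the boundary map to $H^4_x(\cX,\fT_r)$ factors through its cohomology.
So a class in the kernel is unramified, and Theorem \ref{main1} applies.
\end{proof}

Theorem \ref{exp-thm} needs no condition on the reduction, but the arguments of this
section use the smoothness of $\cX$.
\begin{prob}
Extend Theorems \ref{main1} and \ref{main2} to semistable reduction,
and Theorem \ref{main2} to $1$-cycles in higher dimensions.
\end{prob}

\section{$p$-adic Regulators of $K_1$ and Torsion $0$-cycles}\label{reg-sect}
We keep the notation of \S\ref{ur-sect}. Let
\[
\reg:\CH^2(X,1)\ot\Q_p\lra H^1(K,V)
\]
be the $p$-adic regulator. Let $p_g$ be the geometric genus of $X$
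and $\rho(Y)$ the rank of $\Pic(Y)$.
We denote the $p$-primary torsion subgroup of $\CH_0(X)$ by $\CH_0(X)\{p\}$.

\begin{thm}\label{corank}
We have
\[
\mathrm{corank}\,\CH_0(X)\{p\}
=[K:\Q_p](b_2-p_g)+\rho(Y)-\dim_{\Q_p}\mathrm{Im}(\reg).
\]
If $\CH_0(X)\{p\}$ is finite, then the image of $\reg$ contains $H^1_f(K,V)$.
\end{thm}
\begin{proof}
Put $N_r=\Ker[H^3(X,\mu_{p^r}^{\ot2})\to H^3(F,\mu_{p^r}^{\ot2})]$.
By Bloch--Ogus theory and \cite{MS}, this finite group is the middle homology of the
Gersten complex of $K_2$ on $X$ modulo $p^r$, and there is Bloch's exact sequence (cf.\ \cite{AS} \S2)
\begin{equation}\label{bloch}
0\lra\CH^2(X,1)/p^r\lra N_r\lra\CH_0(X)[p^r]\lra0.
\end{equation}
Taking divisors of functions on the closures of curves gives an exact sequence
\[
N_r\overset{\partial}{\lra}\Pic(Y)/p^r\lra\CH^2(\cX)/p^r.
\]
By the purity of $\fT_r$ along $Y$ (\cite{Sato} \S4.4),
\[
\Pic(Y)/p^r\subset H^1(Y,W_r\Omega^1_{Y,\log})\subset H^4_Y(\cX,\fT_r).
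\]
Under these inclusions $\partial$ is the localization map up to sign (\cite{Sato} \S6).
So $\Ker(\partial)$ is the intersection of $N_r$ with the image of $H^3(\cX,\fT_r)$.
By Theorem \ref{main1} it is the whole of that image.

Pass to the limit and put $N=(\varprojlim N_r)\ot\Q\subset H^1(K,V)$.
The map $\Pic(Y)\ot\Q_p\to\CH^2(\cX)^\wedge$ is zero by Proposition \ref{cycles}.
With (T4) we obtain an exact sequence
\[
0\lra H^1_f(K,V)\lra N\lra\Pic(Y)\ot\Q_p\lra0,
\]
in which the first term has dimension $[K:\Q_p](b_2-p_g)$.
By \eqref{bloch}, $N/\mathrm{Im}(\reg)$ is the rational Tate module of $\CH_0(X)$.
Both assertions follow.
\end{proof}

\end{document}
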